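\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb, mathrsfs}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\bA{{\mathbb A}}
\def\WW{{\mathbb W}}
\def\kk{{\mathbf k}}
\def\cO{{\mathcal O}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\I{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\N{{\mathcal N}}
\def\Q{{\mathcal Q}}
\def\cS{{\mathcal S}}
\def\T{{\mathcal T}}
\def\U{{\mathcal U}}
\def\cP{{\mathcal P}}
\def\Fano{{\mathscr F}}
\def\Hom{\operatorname{Hom}}
\def\RHom{\mathbf{R}\!\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\lEnd{{\mathcal E}\!\mathit{nd}\,}
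\def\Ext{\operatorname{Ext}}
\def\Ind{\operatorname{Ind}}
\def\Spec{\operatorname{Spec}}
\def\GL{\operatorname{GL}}
\def\PGL{\operatorname{PGL}}
\def\Gr{\operatorname{Gr}}
\def\prf{\mathcal{P}\!\mathit{erf}\,}
\def\Lotimes{\stackrel{\mathbf L}{\otimes}}
\def\lto{\longrightarrow}
\def\wt{\widetilde}
\def\Ga{\Gamma}
\def\La{\Lambda}

\title[Fano varieties and Murphy's law]{Fano varieties in positive characteristic, Murphy's law, and finite dimensional algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deformations of smooth Fano varieties are unobstructed in characteristic zero.
We show that in positive characteristic they obey Murphy's law in the sense of Vakil.
Every singularity of finite type over $\ZZ/p^e$ appears on the moduli stack of smooth Fano varieties, and even of those with Picard number one.
A complete intersection singularity of finite type over $\ZZ$ appears on this stack if and only if it is smooth in characteristic zero.
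In particular, there are Fano varieties that lift modulo $p^e$ but not modulo $p^{e+1},$ and Fano varieties that lift to characteristic zero only after a prescribed ramified extension.
In the last section it is proved that in positive characteristic any basic finite dimensional algebra is the endomorphism algebra of a vector bundle without higher self-extensions on a Fano variety,
and that any smooth projective variety with a full exceptional collection is a Fano visitor.
\end{abstract}

\maketitle

\section*{Introduction}

A Fano variety is a smooth projective variety with ample anticanonical bundle.
In characteristic zero these varieties have the simplest possible deformation theory.
The Akizuki--Nakano theorem gives $H^2(X, T_X)=0,$ so there are no obstructions, and the moduli stack of Fano varieties over $\QQ$ is smooth.

Such behaviour is rather exceptional.
In the paper \cite{Va} R.~Vakil showed that many natural moduli spaces, for example those of surfaces of general type, satisfy ``Murphy's law'':
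every singularity of finite type over $\ZZ$ appears on them, up to smooth parameters.
Most results of this kind go back to Mn\"ev's theorem on configurations of points and lines \cite{Mn, LV}.
The usual way to turn a configuration into a variety is to blow it up and to take a ramified cover, and these operations destroy the positivity of the anticanonical class.
By the vanishing theorem, no construction valid in all characteristics can do better.

In characteristic $p$ the vanishing theorem is not available, and one may ask which singularities the moduli stack of Fano varieties has there.
In the paper \cite{To} B.~Totaro, extending earlier examples in characteristic two \cite{LR, Ko}, found Fano varieties violating Kodaira vanishing for every $p.$
He used projectivizations of Frobenius pull-backs of tautological bundles on Grassmannians.
M.~Zdanowicz \cite{Zd} studied their deformations by means of equivariant bundles and proved that they do not lift to any ring in which $p\ne 0.$
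Thus, the stack is not smooth over $\ZZ.$
However, we know of no earlier example of a Fano variety with obstructed deformations over its own base field, or of one that lifts modulo $p^2$ but not to characteristic zero.

In this paper we give a complete answer to the question in positive characteristic.
Every singularity of finite type over $\FF_p,$ and more generally over $\ZZ/p^e,$ appears on the moduli stack of Fano varieties of Picard number one.
In mixed characteristic we settle the case of complete intersections: such a singularity appears exactly when its generic fibre is smooth.
Both statements are special cases of Theorem \ref{main}.
Singularities of mixed characteristic that are not complete intersections are covered by this theorem only in part.

The reason for these phenomena is the following.
A representation of $\GL_r$ defines a vector bundle on each Grassmannian $\Gr(r,n).$
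The rank and the degree of this bundle do not depend on $n,$ while the index of the Grassmannian is equal to $n.$
So a smooth zero locus of a section is a Fano variety when $n$ is large, and we show that it remembers the deformations of the representation.
In characteristic zero representations are rigid, and nothing interesting is obtained.
Over $\ZZ$ there are extensions between them, the simplest being the extension of order $N$ given by the scalar matrices in $\mathfrak{gl}_N.$
The idea of passing from modular representations to Fano varieties over large Grassmannians is already present in \cite{To, Zd} for the Frobenius twist.
Our task is to glue representations with prescribed deformation spaces.

Section \ref{cubes_sec} contains the algebraic part of the construction.
There we replace equations $f=0$ by congruences $f=Nz$ and encode the latter by modules over a finite $\ZZ$-algebra.
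In section \ref{fano_sec} these modules are transformed into representations and then into Fano varieties.

The last section concerns a question of A.~Bondal, who asked whether the derived category of any smooth projective variety embeds into that of a Fano variety.
Varieties with this property are called Fano visitors (see \cite{BBF, KKLL}).
In the papers \cite{O1, O2, O3} D.~Orlov realized exceptional collections and finite dimensional algebras on towers of projective bundles.
We show that in characteristic $p$ his construction can be modified, with the help of the inclusion of scalars into $\mathfrak{sl}_p,$ so that the tower is a Fano variety (Theorem \ref{tower_thm}).
This answers Bondal's question in positive characteristic for varieties with a full exceptional collection. The general case is not treated here.

\section{Preliminaries on singularity types, representations, and Grassmannians}

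\subsection{The stack of Fano varieties and singularity types}

Denote by $\Fano$ the stack of smooth proper families whose geometric fibres are connected and have ample anticanonical bundle.
Since these families are canonically polarized, $\Fano$ is an algebraic stack locally of finite type over $\ZZ.$

\begin{definition}\cite{Va}
A {\sf singularity type} is a class of pointed schemes of finite type over $\ZZ$ under the equivalence relation generated by smooth morphisms of pointed schemes.
The type of $(S,s)$ {\sf appears on} $\Fano$ if it is the type of some $(Z,z)$ for which there is a smooth morphism $Z\to\Fano.$
\end{definition}

Let $Z$ be of finite type over $\ZZ$ and let a morphism $Z\to\Fano$ be given by a family $(Y_z).$
Consider a surjection $A'\to A$ of local Artin rings whose kernel is killed by the maximal ideal, a point $z\in Z(A),$ and a smooth $A'$-scheme $Y'$ with an isomorphism $Y'\otimes_{A'}A\cong Y_z.$
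By the infinitesimal criterion, $Z\to\Fano$ is smooth if and only if in each such situation there are a lift $z'\in Z(A')$ of $z$ and an isomorphism $Y'\cong Y_{z'}$ extending the given one.

\subsection{Representations of general linear groups}

Let $G=\GL_r$ over a field $\kk,$ let $E$ be its standard representation, and let $B$ be the group of lower triangular matrices.
For a dominant weight $\lambda=(\lambda_1\ge\cdots\ge\lambda_r)$ put $\nabla(\lambda)=\Ind_B^G\lambda,$ so that $\nabla(1,0,\dots,0)=E.$
A filtration with quotients of this form is called {\sf good}.
A representation has {\sf degree} $d$ if a scalar matrix $t$ acts on it by $t^d.$

Let $P\supset B$ be a group of block lower triangular matrices and let $L\subset P$ be the block diagonal subgroup.
Representations of $L$ are considered as representations of $P,$ and the modules $\nabla_L(\lambda)$ are defined as above.
We use Kempf's vanishing theorem \cite[II.4.5]{Ja} and the following facts.
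\begin{enumerate}
\item[(R1)] $H^*(G,\kk)=\kk,$ and $H^*(G,\nabla(\lambda))=0$ for $\lambda\ne 0$ \cite[II.4.13]{Ja}.
\item[(R2)] A tensor product of modules with good filtrations has a good filtration \cite[II.4.21]{Ja}.
\item[(R3)] If $\lambda$ is dominant for $G,$ then $\mathbf{R}\Ind_P^G\nabla_L(\lambda)=\nabla(\lambda),$ and the evaluation map $\nabla(\lambda)\to\nabla_L(\lambda)$ is surjective \cite[II.4.5, II.5.21]{Ja}.
\end{enumerate}

The next lemma is a form of the well-known reduction of Ext-groups to a Levi subgroup.

\begin{lemma}\label{levi}
Let $M$ be a finite dimensional $L$-module on which the centre of $L$ acts by a character.
Assume that $M$ is filtered by modules $\nabla_L(\lambda)$ with $\lambda$ dominant for $G.$
Then induction gives an isomorphism $\Ext^*_L(M,M)\cong\Ext^*_G(\Ind_P^G M, \Ind_P^G M).$
\end{lemma}
\begin{proof}
Let $P_u$ be the unipotent radical of $P$ and let $P_u^{+}$ be its transpose.
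Choose a central cocharacter $\gamma$ of $L$ that is positive on the roots of $P_u^{+}.$ It acts on $M$ with a single weight $w.$
By (R3) and Frobenius reciprocity, the right-hand side is $\Ext^*_P(\Ind_P^G M, M),$ and there is an exact sequence of $P$-modules
\[
0\lto K\lto \Ind_P^G M\lto M\lto 0.
\]
Restriction to the big cell embeds $\Ind_P^G M$ into $\kk[P_u^{+}]\otimes M,$ and $K$ consists of functions vanishing at the identity. Hence, all $\gamma$-weights of $K$ are less than $w.$

The augmentation ideal of $\kk[P_u]$ has positive $\gamma$-weights.
The normalized Hochschild complex shows that $H^j(P_u, K^{\vee}\otimes M)$ for $j\ge 0$ and $H^j(P_u, M^{\vee}\otimes M)$ for $j>0$ have positive weights too.
Since $\gamma$ is central, these $L$-modules have no cohomology.
The Hochschild--Serre spectral sequence now gives $\Ext_P^*(K,M)=0$ and $\Ext_P^*(M,M)\cong\Ext_L^*(M,M).$
\end{proof}

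\subsection{Homogeneous bundles on Grassmannians}

Let $\Gr=\Gr(r,n),$ where $n>r,$ and let $\U$ be the tautological subbundle.
Denote by $M\mapsto\wt{M}$ the exact tensor functor from representations of $G$ to vector bundles on $\Gr$ that sends $E$ to $\U^{\vee}.$
We put $\cO(1)=\det\U^{\vee},$ so that $\omega_{\Gr}\cong\cO(-n).$ A sheaf is called {\sf acyclic} if all its cohomology groups vanish.

\begin{lemma}\label{bott}
The following statements hold over any field.
\begin{enumerate}
\item[1)] If $\lambda_r\ge 0,$ then $\wt{\nabla(\lambda)}$ is globally generated and has no higher cohomology.
\item[2)] If $r-n\le\lambda_r<0,$ then $\wt{\nabla(\lambda)}$ is acyclic.
\item[3)] Let $M$ be a finite dimensional $G$-module of degree $d\le 0$ such that all coordinates of its weights are at least $r-n.$
Then $H^*(G,M)\to H^*(\Gr,\wt{M})$ is an isomorphism. In particular, $\wt{M}$ is acyclic when $d<0.$
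\end{enumerate}
\end{lemma}
\begin{proof}
By Kempf's theorem, $\wt{\nabla(\lambda)}$ is the derived direct image of the line bundle $\bigotimes_j(\U_j/\U_{j-1})^{-\lambda_j}$ on the variety of flags $\U_1\subset\cdots\subset\U_r\subset\kk^n.$
Statement 1) is (R3) for the group $\GL_n$ and the weight $(\lambda,0,\dots,0).$
The morphism that forgets $\U_r$ has fibres $\PP^{n-r},$ and our line bundle has degree $\lambda_r$ on them. This proves 2).

There are finitely many dominant weights $\lambda$ of degree $d$ with $\lambda_r\ge r-n,$ and any dominant $\mu\le\lambda$ is again of this kind.
By induction on the highest weight and the five lemma, it is enough to check 3) for the corresponding modules $\nabla(\lambda).$
For $\lambda=0$ both sides are $\kk.$ Otherwise $\lambda_r<0,$ and both sides vanish by 2) and (R1).
\end{proof}

\section{Congruences, plane configurations, and cubes}\label{cubes_sec}

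\subsection{Equations and congruences}

Let $f=(f_1,\dots,f_c)$ be polynomials in $x=(x_1,\dots,x_m)$ with integer coefficients, and let $S\subset\bA^m_{\ZZ}$ be their zero scheme.
For a point $s\in S$ we consider the following condition:
\begin{equation*}
\parbox{.85\textwidth}{the Jacobian matrix $\partial f/\partial x$ has rank $c$ at all points of characteristic zero in some neighbourhood of $s$ in $S.$}
\tag{J}
\end{equation*}
Note that (J) holds trivially when $S$ has no points of characteristic zero.
For an integer $N$ denote by $S_N\subset\bA^{m+c}_{\ZZ}$ the scheme given by the equations $f_a(x)=Nz_a,$ where $1\le a\le c.$
The proof of the next lemma is the approximation argument of Tougeron and Elkik (see \cite{El}).

\begin{lemma}\label{approx}
Assume that (J) holds and $s$ has characteristic $p>0.$
Then, for a suitable power $N>1$ of $p,$ there is an \'etale morphism from a neighbourhood of $(s,0)$ in $S\times\bA^c$ to $S_N$ that sends $(s,0)$ to $(s,0).$
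\end{lemma}
\begin{proof}
By (J), there are an affine neighbourhood $\Spec R$ of $s$ in $\bA^m_{\ZZ}$ and $e\ge 0$ such that $p^e$ lies in the ideal of $R$ generated by $f$ and by the $c\times c$ minors of $J=\partial f/\partial x.$
By Cramer's rule, there is an $m\times c$ matrix $C$ over $R$ with $JC\equiv p^e$ modulo $(f).$
For a column $t$ of $c$ new variables we can write $JCt=p^et+Df,$ where $D$ is a square matrix over $R[t].$
Take $d>e$ and $N=p^{d+e}.$ Taylor's formula gives
\[
f(x+p^dCt)=f+p^dJCt+p^{2d}h,
\]
where $h\in R[t]^c$ vanishes for $t=0.$ Consider the morphism
\[
\phi:\Spec R[t]\lto\bA^{m+c}_{\ZZ},\qquad \phi(x,t)=(x+p^dCt,\; t+p^{d-e}h).
\]
We have $\phi^*(f-Nz)=(1+p^dD)f.$
Since $\phi$ is the identity modulo $p,$ it is \'etale near $(s,0).$ The matrix $1+p^dD$ is invertible there.
Hence, $\phi^{-1}(S_N)$ coincides with $S\times\bA^c$ near this point.
\end{proof}

\subsection{Plane configurations}

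Consider a finite bipartite graph without multiple edges, with the set of vertices $I=I_0\sqcup I_1.$
Put $\Omega=(\PP^2)^{I_0}\times(\PP^{2\vee})^{I_1}$ over $\ZZ.$
Each edge defines an {\sf incidence equation} on $\Omega,$ which says that a certain point lies on a certain line.
We need only a weak form of Mn\"ev's theorem \cite{Mn, LV}, but with control over the equations. It is obtained by the classical constructions of von Staudt.

\begin{lemma}\label{staudt}
There are a graph as above with $c$ marked edges and an open subset $\Omega^{\circ}\subset\Omega$ with the following properties.
\begin{enumerate}
\item[1)] The unmarked incidence equations define a subscheme $\Omega'\subset\Omega^{\circ}$ isomorphic to $\PGL_3\times\bA^m,$ and their differentials over $\ZZ$ are linearly independent at each point of $\Omega'.$
\item[2)] Locally on $\Omega'$ the marked equations are equal to $f_1,\dots,f_c$ up to units.
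\end{enumerate}
\end{lemma}
\begin{proof}
We start with four points in general position. Their parameter space is $\PGL_3,$ and they define coordinates in which they are the affine points $(0,0), (1,1)$ and the points at infinity of the two axes.
Then we add vertices one at a time.
A new vertex is either the line through two earlier points or the intersection of two earlier lines, and in the definition of $\Omega^{\circ}$ we require these two elements to be distinct.
The only exception is made for $m$ points $(x_b,x_b),$ which are required to lie on the diagonal and not on the line at infinity.
Each step imposes one or two independent linear equations on a new factor of $\Omega.$
This gives 1), provided that the elements to be joined or intersected are distinct at all points of $\PGL_3\times\bA^m_{\ZZ}.$ This will be evident at each step below.

First we draw the axes, the diagonal, and the line at infinity, and we add the points $(x_b,x_b).$
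Call a polynomial $g\in\ZZ[x]$ constructible if the point $(g,g)$ can be obtained.
Drawing horizontal and vertical lines, we see that a point $(g,g')$ can be obtained if and only if both $g$ and $g'$ are constructible.
Let $g, g', g''$ be constructible.
The line through $(0,0)$ and $(1,g)$ has a point at infinity. Join it with $(0,g'')$ and intersect the result with the vertical line through $(g',g').$
We get the point $(g', gg'+g'').$
In the same way, the line through $(0,0)$ parallel to the line through $(1,0)$ and $(0,1)$ gives the point $(1,-1).$
Thus, all polynomials are constructible.

Finally, for each $a$ we add a new vertex $(f_a,f_a)$ as the intersection of a vertical line with the diagonal, and we join it to the horizontal axis by a marked edge.
\end{proof}

\subsection{Cubes and their deformations}

Fix an integer $N\ge 2.$ Let $\Ga_1$ be the path algebra over $\ZZ$ of the quiver with vertex idempotents $e_0, e_1,$ with arrows $u=e_1ue_0,\; \tau=e_0\tau e_1,$ and with one relation $\tau u=Ne_0.$
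It has the basis $e_0, e_1, u, \tau, u\tau.$ For a finite set $I$ put $\Ga=\Ga_1^{\otimes I}.$

\begin{definition}
A {\sf cube} over a commutative ring $R$ is a right $\Ga\otimes R$-module.
In other words, it is a collection of $R$-modules $V_J,$ where $J\subset I,$ with maps
\[
a_i: V_J\lto V_{J\cup i},\qquad b_i: V_{J\cup i}\lto V_J\qquad (i\notin J)
\]
such that $b_ia_i=N$ and maps with different indices commute.
\end{definition}

For $K\subset I$ let $\Delta_K$ be the cube with $(\Delta_K)_J=\ZZ$ for $J\supset K$ and zero otherwise, and with $a_i=1,\; b_i=N$ for $i\notin K.$
It has a finite projective resolution
\begin{equation}\label{resol}
\Delta_K\cong\bigotimes_{i\in K}\{e_0\Ga_1\stackrel{u}{\lto}e_1\Ga_1\}\otimes\bigotimes_{i\notin K}e_0\Ga_1.
\end{equation}

Fix free $\ZZ$-modules $W_K$ of finite rank for all $K\subset I,$ with $W_K=0$ when $|K|>2.$
A cube over $R$ is called {\sf framed} if $V_J=\bigoplus_{K\subset J}W_K\otimes R$ and all $a_i$ are the natural inclusions.
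In a framed cube $b_i$ acts by $N$ on the summands with $i\notin K.$ So the cube is determined by the remaining components of $b_i,$ which are matrices over $R$
\[
v_i: W_{i}\lto W_{\emptyset},\qquad (q_{ij}, z_{ij}): W_{\{i,j\}}\lto W_j\oplus W_{\emptyset}\qquad (i\ne j).
\]
The only relations that are not automatic are $b_jb_i=b_ib_j$ on $W_{\{i,j\}}.$
Therefore, framed cubes are parametrized by the affine scheme $Z$ with the equations
\begin{equation}\label{cube_eq}
v_jq_{ij}+Nz_{ij}=v_iq_{ji}+Nz_{ji}.
\end{equation}
We denote by $V_z$ the cube corresponding to $z\in Z(R).$
Filtering by $|K|,$ we see that $V_z$ is an iterated extension of the cubes $W_K\otimes\Delta_K\otimes R.$

\begin{lemma}\label{frame}
Let $A'\to A$ be a surjection of local Artin rings and let $z\in Z(A).$
Let $V'$ be a cube over $A'$ with free components and with an isomorphism $V'\otimes_{A'}A\cong V_z.$
Then this isomorphism lifts to $V'\cong V_{z'}$ for some $z'\in Z(A')$ over $z.$
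\end{lemma}
\begin{proof}
Lift each map $W_K\to (V_z)_K$ to $V'_K.$ Composing with the maps $a_i,$ we get morphisms $\bigoplus_{K\subset J}W_K\otimes A'\to V'_J$ that commute with all $a_i.$
They are isomorphisms by Nakayama's lemma.
\end{proof}

\begin{proposition}\label{universal}
For any $f,$ any $s\in S,$ and any $N\ge 2$ one can choose $I$ and $(W_K)$ so that an open subset of $Z$ has a smooth morphism to $S_N$ whose image contains $(s,0).$
\end{proposition}
\begin{proof}
Take the graph from Lemma \ref{staudt}. Put $W_{\emptyset}=\ZZ^3,$ $W_i=\ZZ$ for $i\in I_0,$ $W_j=\ZZ^2$ for $j\in I_1,$ and $W_{\{i,j\}}=\ZZ$ for the edges. All other $W_K$ are zero.
Let $\wt{\Omega}$ be the scheme of collections $(v_i)_{i\in I}$ of matrices of maximal rank. Taking images, we get a smooth surjection $\wt{\Omega}\to\Omega.$
For $j\in I_1$ the linear form $\ell_j=\det(v_j,-)$ is surjective, and its kernel is the image of $v_j.$
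The incidence equations on $\wt{\Omega}$ are the functions $y_{ij}=\ell_j(v_i).$

Let $Z^{\circ}\subset Z$ be the open subset where all $v_i$ have maximal rank and the scalars $q_{ji}$ are invertible for all edges $\{i,j\}$ with $i\in I_0,\; j\in I_1.$
On $Z^{\circ}$ equation (\ref{cube_eq}) determines $q_{ij}$ uniquely, and after the elimination of $q_{ij}$ it becomes
\[
y_{ij}=Nw_{ij},\quad\text{where}\quad w_{ij}=q_{ji}^{-1}\ell_j(z_{ij}-z_{ji}).
\]
Thus, $Z^{\circ}$ has a smooth surjective morphism to the scheme $\wt{\Omega}_N$ of pairs $(v,w)$ with $y(v)=Nw.$

Choose a point $\omega\in\wt{\Omega}$ over $(1,s)\in\Omega'.$ Write $y=(y',y''),$ where $y'$ are the unmarked equations and $y''$ are the marked ones.
Extend the functions $x$ from the preimage of $\Omega'$ to a neighbourhood of $\omega.$
By Lemma \ref{staudt}, near $\omega$ the morphism $(x,y')$ to an affine space is smooth, and $y''=Uf(x)+Hy'$ for some matrices $U, H$ with $U$ invertible.
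After the change of variables $z=U^{-1}(w''-Hw'),$ the equations of $\wt{\Omega}_N$ take the form
\[
y'=Nw',\qquad f(x)=Nz.
\]
Hence, near $(\omega,0)$ the morphism $(x,z,w')$ from $\wt{\Omega}_N$ to the product of $S_N$ and an affine space is a base change of $(x,y').$
It is smooth, and its composition with the projection to $S_N$ sends $(\omega,0)$ to $(s,0).$
\end{proof}

\section{Fano varieties with prescribed deformation spaces}\label{fano_sec}

\subsection{From cubes to representations}

We keep $N,$ $I=\{1,\dots,l\},$ and $(W_K)$ fixed, and we assume that $l\ge 1$ and $W_{\emptyset}\ne 0.$
Let $\mathfrak{g}=\mathfrak{gl}_N$ be the adjoint representation of $\GL_N$ over $\ZZ.$
The algebra $\Ga_1$ acts on $\ZZ\oplus\mathfrak{g}$: the arrow $u$ is the inclusion of scalar matrices, and $\tau$ is the trace.
By the Euler sequence, $\mathfrak{g}/\ZZ$ is the module of vector fields on $\PP^{N-1},$ i.e. it is $\nabla(\theta)$ with $\theta=(1,0,\dots,0,-1).$

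Put $r=Nl,$ $G=\GL_r,$ and $L=(\GL_N)^l,$ and let $P$ be the corresponding parabolic subgroup.
Denote by $\theta_i$ the weight $\theta$ of the $i$-th factor and put
\[
\chi=\prod_{i=1}^l{\det}_i^{\,2(l-i+1)},\qquad \lambda_K=\chi+\sum_{i\in K}\theta_i .
\]
The weights $\lambda_K$ are dominant for $G,$ all their coordinates are positive, and they have the same degree $d=Nl(l+1)>1.$
Consider the representation
\[
T=\Ind_P^G\bigl((\ZZ\oplus\mathfrak{g})^{\boxtimes l}\otimes\chi\bigr).
\]
The algebra $\Ga$ acts on it by functoriality.
The $L$-module in brackets is filtered by the modules $\nabla_L(\lambda_K).$
By (R3) and base change on $G/P,$ its higher derived inductions vanish, and $T$ is a free $\ZZ$-module whose formation commutes with base change. The same is true for each $\nabla(\lambda_K).$

\begin{proposition}\label{rep}
For any $z\in Z(R)$ the representation $M_z=V_z\otimes_{\Ga}T$ has a filtration with quotients $W_K\otimes\nabla(\lambda_K)\otimes R.$
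If $R=\kk$ is a field, then the natural map $V_z\to\RHom_G(T_{\kk}, M_z)$ is an isomorphism.
\end{proposition}
\begin{proof}
The tensor product of the resolution (\ref{resol}) with $T$ is obtained by induction from the resolution $\boxtimes_{i\in K}\{\ZZ\to\mathfrak{g}\}\otimes\chi$ of $\nabla_L(\lambda_K).$
Therefore, $\Delta_K\Lotimes_{\Ga}T\cong\nabla(\lambda_K).$ This gives the filtration and shows that $M_z\cong V_z\Lotimes_{\Ga}T.$

Now let $\kk$ be a field. By (R1) and (R2), the $\GL_N$-module $\kk\oplus\mathfrak{g}_{\kk}$ has no higher self-extensions, and the dimension of its endomorphism algebra is the same as in characteristic zero, i.e. it is $5.$
The operators $e_0,e_1,u,\tau,u\tau$ are linearly independent, so this algebra is $\Ga_1\otimes\kk.$
The K\"unneth formula and Lemma \ref{levi} give $\RHom_G(T_{\kk},T_{\kk})\cong\Ga\otimes\kk.$
Since $V_z$ has a finite resolution by finitely generated projective $\Ga\otimes\kk$-modules, the second statement follows.
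\end{proof}

\subsection{Zero loci and their deformations}

The rank $\rho$ of $M=M_z$ and its weights do not depend on $z.$ Consider the representations
\begin{equation}\label{list}
\kk,\quad E,\quad E^{\vee}\otimes E,\quad T_{\kk}^{\vee}\otimes M,\quad M^{\vee}\otimes M,\quad M
\end{equation}
and their tensor products with $\bigwedge^jM^{\vee}$ for $0\le j\le\rho.$
We fix $n$ so large that all coordinates of their weights are at least $r-n,$ and also
\[
n>\rho d/r,\qquad r(n-r)\ge\rho+3.
\]
Put $\Gr=\Gr(r,n)$ over $\ZZ,$ $\T=\wt{T},$ and $\F_z=\wt{M_z}=V_z\otimes_{\Ga}\T.$
By Lemma \ref{bott}, the spaces $H^0(\Gr,\F_z)$ form a vector bundle on $Z.$
Let $\wt{Z}$ be the open subset of its total space consisting of pairs $(z,\sigma)$ with $\sigma$ transversal to the zero section.
The zero schemes $Y_{z,\sigma}\subset\Gr$ form a smooth projective family over $\wt{Z}.$

\begin{lemma}\label{cohom}
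Let $(z,\sigma)$ be a point of $\wt{Z}$ over a field $\kk.$ Put $Y=Y_{z,\sigma}$ and $\F=\F_z,$ and let $\I$ be the ideal sheaf of $Y.$ Then the following properties hold:
\begin{enumerate}
\item[1)] $H^*(Y,\cO_Y)=\kk$ and $H^1(Y,T_{\Gr}|_Y)=0;$
\item[2)] the natural map $V_z\to\RHom_Y(\T|_Y,\F|_Y)$ is an isomorphism;
\item[3)] the sheaf $\I^2\otimes\F$ is acyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
The sheaf $\cO_Y$ has the Koszul resolution with terms $\bigwedge^j\F^{\vee}.$
Let $M'$ be one of the first five representations in (\ref{list}). Its degree is $0$ or $1,$ so $M'\otimes\bigwedge^jM^{\vee}$ has negative degree for $j>0.$
By Lemma \ref{bott}, the restriction
\begin{equation}\label{restr}
H^*(\Gr,\wt{M'})\lto H^*(Y,\wt{M'}|_Y)
\end{equation}
is an isomorphism. Together with Lemma \ref{bott} and Proposition \ref{rep}, this gives 2) and the first part of 1).
It also shows, in view of (R1) and (R2), that $\U^{\vee}$ and $\lEnd\U$ have no higher cohomology on $Y.$
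The second part of 1) follows from the exact sequence
\[
0\lto\lEnd\U\lto(\U^{\vee})^{\oplus n}\lto T_{\Gr}\lto 0.
\]

The bundles $\bigwedge^j\F^{\vee}\otimes\F$ are acyclic for $j\ge 2.$ Hence, the first of the maps
\[
H^*(\Gr,\F^{\vee}\otimes\F)\lto H^*(\Gr,\I\otimes\F)\lto H^*(\Gr,\I/\I^2\otimes\F)\cong H^*(Y,\F^{\vee}\otimes\F|_Y)
\]
is an isomorphism. The composition is the isomorphism (\ref{restr}). So the second map is an isomorphism too, and this is 3).
\end{proof}

\begin{lemma}\label{is_fano}
The smooth morphism $\wt{Z}\to Z$ is surjective. The geometric fibres $Y_{z,\sigma}$ are Fano varieties of Picard number one.
\end{lemma}
\begin{proof}
We work over an algebraically closed field. All coordinates of the weights $\lambda_K$ are positive. By Lemma \ref{bott}, the bundle $\F(-1)$ is filtered by globally generated bundles without higher cohomology,
and hence it is globally generated. Therefore, $\F$ is ample, and its sections generate $1$-jets at each point.
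The sections that vanish non-transversally at a given point form a subset of codimension $\dim\Gr+1.$ So a general section is transversal.

The variety $Y$ is nonempty and connected by Lemma \ref{cohom}. Since $\det\F\cong\cO(\rho d/r),$ its anticanonical bundle $\cO(n-\rho d/r)|_Y$ is ample.

For the Picard number we repeat the usual proof of Sommese's theorem (see \cite[7.1]{La}).
The section $\sigma$ defines an ample divisor in $\operatorname{Proj}\operatorname{Sym}\F.$ Its complement is smooth and affine, and it is an $\bA^{\rho-1}$-bundle over $\Gr\setminus Y.$
Artin's vanishing theorem gives $H^i_c(\Gr\setminus Y,\QQ_{\ell})=0$ for $i\le\dim Y,$ where $\ell$ is invertible in the field.
As $\dim Y\ge 3,$ the space $H^2(Y,\QQ_{\ell})\cong H^2(\Gr,\QQ_{\ell})$ is one-dimensional.
\end{proof}

\begin{proposition}\label{smooth}
The morphism $\wt{Z}\to\Fano$ defined by the family $(Y_{z,\sigma})$ is smooth.
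\end{proposition}
\begin{proof}
We apply the infinitesimal criterion. Let $A'\to A$ be as there, let $(z,\sigma)\in\wt{Z}(A),$ and let $Y'$ be a smooth lift of $Y=Y_{z,\sigma}$ to $A'.$
All references to Lemma \ref{cohom} below concern the closed fibre.

By Lemma \ref{cohom} 1), the embedding $Y\subset\Gr_A$ extends to a morphism $Y'\to\Gr_{A'},$ which is again a closed embedding.
Let $\I$ and $\I'$ be the ideal sheaves of $Y$ and $Y',$ and let $\N$ and $\N'$ be the normal bundles.
Since $Y'$ is smooth, the sheaves $\I'$ and $\I'^2$ are flat over $A'$ and reduce to $\I$ and $\I^2.$
We identify $\N$ with $\F_z|_Y$ by means of $d\sigma.$

Consider the cube $V'=\Hom_{Y'}(\T|_{Y'},\N').$
By Lemma \ref{cohom} 2) and the base change theorem, its components are free over $A',$ and
\[
V'\otimes_{A'}A\cong\Hom_Y(\T|_Y,\F_z|_Y)\cong V_z.
\]
Lemma \ref{frame} gives a lift $z'\in Z(A')$ of $z$ with $V'\cong V_{z'}.$
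The evaluation map
\[
\epsilon:\F_{z'}|_{Y'}=V'\otimes_{\Ga}\T|_{Y'}\lto\N'
\]
reduces to our identification of $\F_z|_Y$ with $\N.$ Hence, it is an isomorphism.
Its inverse is a section of $\I'/\I'^2\otimes\F_{z'}$ that reduces to the class of $\sigma.$

By Lemma \ref{cohom} 3) and flatness, the sheaves $\I'^2\otimes\F_{z'}$ and $\I^2\otimes\F_z$ are acyclic.
The acyclicity of the first shows that $\epsilon^{-1}$ comes from a section $\sigma'$ of $\I'\otimes\F_{z'}.$
The acyclicity of the second shows that $\sigma'$ reduces to $\sigma.$
Thus, $(z',\sigma')\in\wt{Z}(A')$ is a lift of $(z,\sigma),$ and $Y'\subset Y_{z',\sigma'}.$
These two schemes are flat over $A'$ and coincide over $A.$ Therefore, they are equal.
\end{proof}

\subsection{Murphy's law for Fano varieties}

Now we can put the constructions together.

\begin{theorem}\label{main}
Let $S\subset\bA^m_{\ZZ}$ be given by equations $f_1,\dots,f_c,$ and let $s\in S.$
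Assume that the Jacobian matrix has rank $c$ at all points of characteristic zero in a neighbourhood of $s$ in $S.$
Then there are a scheme $Z^*$ of finite type over $\ZZ$ and smooth morphisms
\[
S\longleftarrow Z^*\lto\Fano
\]
such that the image of the first contains $s,$ and the second is given by a family of Fano varieties of Picard number one.
\end{theorem}
\begin{proof}
If $s$ has characteristic zero, then $S$ is smooth over $\ZZ$ near $s,$ and we can take the constant family with fibre $\PP^1.$
Otherwise, choose $N$ by Lemma \ref{approx} and then $I$ and $(W_K)$ by Proposition \ref{universal}.
By Lemma \ref{is_fano}, an open subset of $\wt{Z}$ has a smooth morphism to $S_N$ whose image contains $(s,0).$
Let $Z^*$ be its base change along the \'etale morphism of Lemma \ref{approx}.
It is smooth over $S\times\bA^c,$ and its image contains $(s,0).$ It is also \'etale over $\wt{Z}$ and, hence, smooth over $\Fano$ by Proposition \ref{smooth}.
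\end{proof}

\begin{corollary}\label{murphy}
Let $(S,s)$ be a pointed scheme of finite type over $\ZZ.$
\begin{enumerate}
\item[1)] If $S$ is a scheme over $\ZZ/p^e,$ then the type of $(S,s)$ appears on $\Fano.$
\item[2)] If $\cO_{S,s}$ is a complete intersection, then the type of $(S,s)$ appears on $\Fano$ if and only if some neighbourhood of $s$ has smooth fibre over $\QQ.$
\end{enumerate}
In both cases it is enough to use varieties of Picard number one.
\end{corollary}
\begin{proof}
In the first case any l	ocal presentation of $S$ satisfies (J).
In the second case the condition is necessary, because $\Fano_{\QQ}$ is smooth.
If it holds, then (J) is satisfied by any regular sequence that defines $S$ near $s$ in an affine space.
\end{proof}

Any scheme of finite type over $\overline{\FF}_p$ is defined over a finite field.
So all singularities of such schemes occur, up to smooth parameters, in the deformation spaces of Fano varieties over $\overline{\FF}_p.$
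In particular, the moduli stack has components that are nonreduced everywhere.
The theorem also applies to the lifting problem.

\begin{corollary}
Let $\kk=\overline{\FF}_p,$ let $\WW$ be its ring of Witt vectors, and let $e\ge 1.$
There are Fano varieties $X_1, X_2$ of Picard number one over $\kk$ such that, for any complete noetherian local $\WW$-algebra $A$ with residue field $\kk,$
\begin{enumerate}
\item[1)] $X_1$ lifts to $A$ if and only if $p^e=0$ in $A;$
\item[2)] $X_2$ lifts to $A$ if and only if $p$ is an $e$-th power in $A.$
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} to the points of characteristic $p$ of $\Spec\ZZ/p^e$ and $\Spec\ZZ[x]/(x^e-p),$ and choose a $\kk$-point of $Z^*.$
Both morphisms from $Z^*$ are smooth. Hence, the corresponding Fano variety lifts to $A$ exactly when the corresponding $\kk$-point of $S$ does.
\end{proof}

\begin{remark}{\rm
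We do not know whether the assumption of complete intersection can be removed from Corollary \ref{murphy} 2).
}\end{remark}

\section{Fano realizations of finite dimensional algebras}

\subsection{Towers of projective bundles for directed algebras}

In this section $\kk$ is an arbitrary field of characteristic $p>0,$ and $\Gr=\Gr(p,n)$ with $n>p.$
Let $\cS\subset\lEnd\U$ be the bundle of traceless endomorphisms.
The identity has trace zero, and so there is an exact sequence of vector bundles
\begin{equation}\label{sl}
0\lto\cO\lto\cS\lto\Q\lto 0.
\end{equation}
The bundle $\Q$ has rank $q=p^2-2$ and trivial determinant, and the trace form makes it self-dual.

\begin{lemma}\label{sl_lem}
The bundle $\cS^{\vee}$ is acyclic, and the bundle $\Q^{\vee}(2)$ is globally generated.
\end{lemma}
\begin{proof}
We have $\cS^{\vee}\cong\wt{\nabla(\theta)},$ which is acyclic by Lemma \ref{bott}.
The bundle $(\lEnd\U)(1)\cong\bigwedge^{p-1}\U^{\vee}\otimes\U^{\vee}$ is globally generated, and the commutator map $\lEnd\U\otimes\lEnd\U\to\cS$ is surjective.
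Hence, $\cS(2)$ and its quotient $\Q(2)\cong\Q^{\vee}(2)$ are globally generated.
\end{proof}

A finite dimensional algebra $\La$ is called {\sf directed} if it has a complete set of orthogonal idempotents $e_1,\dots,e_l$ such that $e_i\La e_i=\kk$ and $e_i\La e_j=0$ for $j>i.$
Let $P_i=e_i\La,$ let $\Theta_i$ be the radical of $P_i,$ and let $S_i=P_i/\Theta_i.$
Put $\La_i=\End(P_1\oplus\cdots\oplus P_i).$ Then $\Theta_i$ is a $\La_{i-1}$-module, and $\La_i$ is the one-point extension of $\La_{i-1}$ by this module.

The construction below follows \cite{O2} and \cite[\S 5.1]{O3}.
In these papers the bundle attached to $\Theta_i$ is embedded into a large sum of very positive line bundles.
We embed it into its product with $\cS$ instead, and then the ranks of all bundles are independent of $n.$
We write $\PP(\F)$ for the variety of lines in $\F,$ and we use the same letter for a bundle and for its pull-backs.

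\begin{proposition}\label{tower}
Fix $m\ge 2.$ There are smooth projective varieties $X_0=\Spec\kk,$ $X_1,\dots,X_l$ and fully faithful functors $\Phi_i:\prf\La_i\to\prf X_i$ such that
\begin{enumerate}
\item[1)] $X_i=\PP(\F_i),$ where $\F_i=(\Phi_{i-1}(\Theta_i)\boxtimes\Q)\oplus\cO^{\oplus m}$ is a vector bundle on $X_{i-1}\times\Gr;$
\item[2)] for $j\le i$ the functor $\Phi_i$ sends $S_j$ to the line bundle $\cL_j=\cO_{\PP(\F_j)}(-1).$
\end{enumerate}
\end{proposition}
\begin{proof}
We construct by induction vector bundles $\cP_1,\dots,\cP_i$ on $X_i$ whose sum has endomorphism algebra $\La_i$ and no higher self-extensions.
The functor $\Phi_i$ is the derived tensor product with this sum.

Suppose that this has been done for $i-1.$ By 2), the object $\E=\Phi_{i-1}(\Theta_i)$ is a vector bundle filtered by the line bundles $\cL_j$ with $j<i.$ Thus, $X_i$ is defined.
Let $\cP_i$ be the pull-back of the extension obtained from (\ref{sl}) along the tautological map:
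\[
\begin{array}{ccccccccc}
0&\lto&\E&\lto&\cP_i&\lto&\cL_i&\lto&0\\
&&\|&&\downarrow&&\downarrow\\
0&\lto&\E&\lto&\E\boxtimes\cS&\lto&\E\boxtimes\Q&\lto&0.
\end{array}
\]
Let $\G$ be in the image of $\Phi_{i-1}.$ It has no cohomology, because the bundles $\cL_j$ are acyclic.
Therefore, the right vertical arrow induces an isomorphism
\[
\RHom(\E\boxtimes\Q,\G)\cong\RHom(\F_i,\G)\cong\RHom(\cL_i,\G).
\]
It follows from the diagram and Lemma \ref{sl_lem} that
\[
\RHom(\cP_i,\G)\cong\RHom(\E\boxtimes\cS,\G)\cong\RHom(\E,\G)\otimes\mathbf{R}\Ga(\Gr,\cS^{\vee})=0.
\]
We also have $\RHom(\G,\cL_i)=0.$ Hence, for $j<i$ we get $\RHom(\cP_i,\cP_j)=0$ and
\[
\RHom(\cP_j,\cP_i)\cong\RHom(\cP_j,\E)\cong\Theta_ie_j,\qquad
\RHom(\cP_i,\cP_i)\cong\RHom(\cP_i,\cL_i)\cong\kk.
\]
So $\cP=\bigoplus_{j\le i}\cP_j$ has no higher self-extensions, and $\End\cP$ is the one-point extension of $\La_{i-1}$ by $\Theta_i.$
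Finally, each $\cL_j$ with $j\le i$ belongs to the subcategory generated by $\cP,$ and $\RHom(\cP,\cL_j)\cong S_j.$ This proves 2).
\end{proof}

\begin{proposition}\label{tower_fano}
If $m=q\dim\La$ and $n>4lm,$ then $X=X_l$ is a Fano variety.
\end{proposition}
\begin{proof}
Let $h_i$ be the class of $\cO(1)$ on the $i$-th copy of $\Gr.$ Put $\xi_i=-c_1(\cL_i)$ and
\[
\eta_i=\xi_i+2(h_1+\cdots+h_i).
\]
We claim that all $\eta_i$ are nef. Indeed, the twist of $\F_i^{\vee}$ by $2(h_1+\cdots+h_i)$ is filtered by nef line bundles and by the bundles
$\cL_j^{-1}(2h_1+\cdots+2h_{i-1})\boxtimes\Q^{\vee}(2)$ with $j<i.$
The latter are nef by induction and Lemma \ref{sl_lem}, and an extension of nef bundles is nef.

The formula for the canonical class of a projective bundle gives
\[
-K_X=n\sum_i h_i+\sum_j\mu_j\xi_j,\quad\text{where}\quad \mu_j=m+q\Bigl(\dim\Theta_j-\sum_i[\Theta_i:S_j]\Bigr).
\]
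By the choice of $m,$ we have $0<\mu_j<2m.$ Hence, all coefficients in the expression
\[
-K_X=\sum_j\mu_j\eta_j+\sum_i\Bigl(n-2\sum_{j\ge i}\mu_j\Bigr)h_i
\]
are positive. The sum of a nef relatively ample class and the pull-back of an ample class is ample. Applying this along the tower, we conclude that $-K_X$ is ample.
\end{proof}

\subsection{Exceptional collections and basic algebras}

We use two theorems of Orlov.
Any proper pretriangulated DG category with a full exceptional collection has a fully faithful functor to the category of perfect complexes on a tower of projective bundles \cite[Th. 5.8]{O1}.
Further, let $A$ be a {\sf basic} finite dimensional algebra, i.e. an algebra whose quotient by the radical is a product of copies of $\kk.$
Then $A$ is the endomorphism algebra of a vector bundle without higher self-extensions on a tower of projective bundles \cite[\S 5.2]{O3}.

\begin{theorem}\label{tower_thm}
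Let $\kk$ be a field of positive characteristic.
\begin{enumerate}
\item[1)] Any proper pretriangulated DG category over $\kk$ with a full exceptional collection has a fully faithful functor to the category of perfect complexes on a Fano variety.
In particular, any smooth projective variety with a full exceptional collection is a Fano visitor.
\item[2)] For any basic finite dimensional $\kk$-algebra $A$ there are a Fano variety $X$ and a vector bundle $\E$ on $X$ such that $\End\E\cong A$ and $\Ext^j(\E,\E)=0$ for all $j>0.$
\end{enumerate}
\end{theorem}
\begin{proof}
Let $Y$ be the tower provided by the corresponding theorem of Orlov.
It has a full strong exceptional collection of line bundles.
Such a collection is constructed by induction: at each step we multiply the collection on the base by the powers of $\cO(1),$ having twisted $\cO(1)$ by a sufficiently ample line bundle from the base.
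Let $\G$ be the sum of this collection. The algebra $\La=\End\G$ is directed, and $\RHom(\G,-)$ is an equivalence between $\prf Y$ and $\prf\La.$
By Propositions \ref{tower} and \ref{tower_fano}, there is a fully faithful functor $\Phi:\prf\La\to\prf X$ with $X$ a Fano variety. This proves 1).

Now let $\E_0$ be the bundle on $Y$ that realizes $A.$ After twisting $\E_0$ by a sufficiently ample line bundle, the complex $\RHom(\G,\E_0)$ is a $\La$-module.
The functor $\Phi$ sends simple modules to line bundles and, hence, all finite dimensional modules to vector bundles.
Thus, $\E=\Phi(\Hom(\G,\E_0))$ has the required properties.
\end{proof}

\end{document}
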